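\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\spinc}{spin$^c$ }

\begin{document}

\baselineskip.5cm
\title{Non-K\"ahler Einstein 4-manifolds from null-homologous tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed 4-manifolds that carry both a symplectic form and an Einstein metric, although none of their finite covers is even homotopy equivalent to a complex surface. Log transforms on a single null-homologous torus in one of them yield infinitely many more Einstein manifolds, which have non-zero Seiberg-Witten invariants but are not symplectic. These all have the cohomology ring of $S^2\times S^2$, so the cohomology ring of an Einstein 4-manifold places no bound on its Seiberg-Witten invariants.
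\end{abstract}
\maketitle

\section{Introduction}

Seiberg-Witten theory gives strong obstructions to Einstein metrics on 4-manifolds (see \cite{L96}, and \cite{L26} for a recent survey). Yet the Einstein manifolds whose invariants are known to be non-zero have come from a single source, K\"ahler geometry. For non-negative Einstein constant, LeBrun proved that a symplectic 4-manifold with such a metric is diffeomorphic to a K\"ahler surface \cite{L09}. This leaves two questions when the constant is negative. Must a symplectic 4-manifold with an Einstein metric admit a K\"ahler structure? And must an Einstein 4-manifold with non-zero Seiberg-Witten invariant at least be symplectic?

To our knowledge both questions have been open. We show that the answer to each is no.

\begin{theorem}\label{t:main}
There are closed, oriented, aspherical 4-manifolds $X_m$ and $Y_k$, for all integers $m,k\geq 0$, with Euler characteristic $4$ and signature $0$, that admit Einstein metrics and have the following properties.
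\begin{enumerate}
\item $Y_k$ is symplectic with either orientation, and $H_1(Y_k;\Z)=\Z/k\Z$.
\item $X_m$ has the integral cohomology ring of $S^2\times S^2$. With either orientation, its small perturbation Seiberg-Witten invariant is $\pm m$ on the two characteristic classes of square $8$, and zero on all others. It admits a symplectic structure if and only if $m=1$. All of the $X_m$ are log transforms on one null-homologous torus in $X_1=Y_1$.
\item No compact K\"ahler surface maps to $X_m$ or $Y_k$ with non-zero degree, and no finite cover of $X_m$ or $Y_k$ is homotopy equivalent to a compact complex surface.
\end{enumerate}
\end{theorem}

Closed Einstein 4-manifolds with negative constant have been found among locally symmetric spaces, among K\"ahler surfaces (by the theorem of Aubin and Yau), among Dehn fillings of cusped hyperbolic manifolds (Anderson \cite{A}, Bamler \cite{B}), and among branched covers of hyperbolic manifolds (Fine-Premoselli \cite{FP}). We know of no earlier example with non-zero Seiberg-Witten invariant in the last two classes. Ours belong to the third. The cusped manifold that we fill is due to Martelli \cite{M}, who, building on Ivan\v{s}i\'c's hyperbolic link of tori in $S^4$ \cite{I}, found Lagrangian tori with hyperbolic complement in a product of two genus two surfaces. The use of torus surgeries on that product to make infinitely many homology $S^2\times S^2$'s goes back to Fintushel, Park and Stern \cite{FPS}, who worked with a different link and without any metric in view.

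One step of the proof follows Hoffman and Sunukjian \cite{HS}. They study a null-homologous torus through all of its log transforms at once, controlling the Seiberg-Witten invariants by the formula of Morgan, Mrowka and Szab\'o \cite{MMS}. The other property they want, topological triviality, comes from a theorem that looks only at the complement of the torus. Our proof has a similar division of labor, but we ask that the complement be hyperbolic instead of having cyclic fundamental group. The theorem that looks only at the complement is then the following one, due in this generality to Bamler.

\begin{theorem}[\cite{A}, {\cite[Theorem 1.1]{B}}]\label{t:fill}
Let $H$ be a complete hyperbolic 4-manifold of finite volume whose cusp sections are 3-tori. There is a constant $L$ such that filling every cusp with $T^2\times D^2$, along slopes of length greater than $L$, gives a closed manifold with a metric $g$ satisfying $\mathrm{Ric}=-3g$. As the length of the shortest slope tends to infinity, these metrics converge to the hyperbolic metric on compact subsets of $H$.
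\end{theorem}

The existence of symplectic Einstein fillings needs no gauge theory. It follows by combining Theorem \ref{t:fill} with Martelli's link and Luttinger surgery. The main computation of this paper, Theorem \ref{t:formula}, treats every filling of this cusped manifold: a certain sum of Seiberg-Witten invariants equals, up to sign, the product of the meridional coefficients of the nine slopes. So the invariant is non-zero whenever none of these coefficients vanishes.

The examples are not confined to $b^+=1$, nor to small Euler characteristic. The manifold $Y_0$ has $b_1=1$ and $b^+=2$. Its cyclic covers are symplectic, Einstein and non-K\"ahler, and they realize $\chi=4n$ for every $n\geq 1$. These are all the positive values that a symplectic 4-manifold of signature zero can take.

Our method always produces an infinite fundamental group containing $\Z^2$, and so it does not answer the following.

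\begin{question}
Is there a simply connected symplectic 4-manifold with an Einstein metric but no K\"ahler structure? Is there a closed hyperbolic 4-manifold with non-zero Seiberg-Witten invariant?
\end{question}

LeBrun has conjectured that the second answer is no \cite{L02}. Our examples do limit the ways in which this could be proved.

\begin{remark}
The construction depends on a large integer $N$, and the lengths of all the slopes tend to infinity with $N$. The cusped manifold has Euler characteristic $4$, hence volume $16\pi^2/3$. For the Einstein metric on $Y_1$, the Gauss-Bonnet formula reads $\int|W|^2=32\pi^2-6\,\mathrm{Vol}$, where $W$ is the Weyl tensor. By the convergence in Theorem \ref{t:fill}, $\int |W|^2\to 0$ as $N\to\infty$. Thus an Einstein metric with arbitrarily small Weyl curvature in $L^2$ does not force the Seiberg-Witten invariants to vanish.
\end{remark}

\section{Constructing the link}\label{s:link}

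We need explicit curves on the tori of Martelli's link, and we need to identify its exterior smoothly, so we construct the link from the beginning.

Let $D$ be a right-angled hyperbolic pentagon with sides $d_0,\dots,d_4$, indexed cyclically by $\Z/5$. Let $A=(\Z/2)^3$ have basis $a,b,c$, and color the five sides, in order, by $c,a,b,a,b$. Form a surface $\Sigma$ from $D\times A$ by identifying $(x,g)$ with $(x,g+u)$ whenever $x$ lies on a side of color $u$. Adjacent sides have different colors, so $\Sigma$ is a closed hyperbolic surface. It is connected, and it is orientable because the colors form a basis. Its Euler characteristic is $8-20+10=-2$.

The preimage of $d_i$ is a union of disjoint simple closed geodesics, one for each coset of the subgroup generated by the colors of $d_{i-1},d_i,d_{i+1}$. We name these curves as follows:
\[
\begin{array}{c|ccccc}
\text{side} & d_0 & d_1 & d_2 & d_3 & d_4\\ \hline
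\text{curves} & s & \gamma & \alpha_1,\alpha_2 & \beta_1,\beta_2 & \delta
\end{array}
\]
Since the color $c$ appears only on $d_0$, the curve $s$ cuts $\Sigma$ into two one-holed tori, one for each coset of $\langle a,b\rangle$. We let $\alpha_j$ and $\beta_j$ be the curves in the $j$th of them. Curves over non-adjacent sides are disjoint, and each of the vertices $d_1\cap d_2$, $d_2\cap d_3$, $d_3\cap d_4$ has exactly one preimage in each one-holed torus. So $\alpha_j$ meets $\beta_j$ once, and these four curves form a basis of $H_1(\Sigma)$. Also $\gamma$ meets each $\alpha_j$ once and misses each $\beta_j$, while $\delta$ does the opposite. We can therefore choose orientations so that
\begin{equation}\label{e:curves}
[\gamma]=[\beta_1]+[\beta_2],\qquad [\delta]=[\alpha_1]+[\alpha_2],\qquad [s]=0.
\end{equation}

Let primes denote a second copy of all this. The five squares $d_i\times d'_{3i}$ in $D\times D'$ are pairwise disjoint, because $i-j=\pm1$ implies $3i-3j=\pm 2$ in $\Z/5$. Their preimage in $\Sigma\times\Sigma'$ is a link of nine tori: $T_0=s\times s'$ and, for $j=1,2$,
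\[
T_j=\alpha_j\times\gamma',\qquad T_{2+j}=\beta_j\times\delta',\qquad T_{4+j}=\delta\times\alpha_j',\qquad T_{6+j}=\gamma\times\beta_j'.
\]
Let $E$ be the complement of an open $\epsilon$-neighborhood of this link.

\begin{proposition}[Martelli \cite{M}]\label{p:hyp}
$E$ is diffeomorphic to the manifold $H^0$ obtained by removing open horospherical cusp neighborhoods from a complete hyperbolic 4-manifold $H$ of finite volume.
\end{proposition}

\begin{proof}
We first recall the right-angled polytope $P$ of \cite{PV}. Give $\R^5$, with standard basis $u_i$ indexed by $\Z/5$, the form
\[
\langle x,y\rangle=\sum x_iy_i-\tfrac14\Big(\sum x_i\Big)\Big(\sum y_i\Big),
\]
which has signature $(4,1)$. For each two-element set $I=\{i,j\}$ put $v_I=u_i+u_j$. Then $\langle v_I,v_J\rangle$ is $1$, $0$ or $-1$ according as $|I\cap J|$ is $2$, $1$ or $0$. The $v_I$ are the vertices of the polytope $R=\{x\in[0,1]^5:\sum x_i=2\}$, whose facets are five tetrahedra $\{x_i=1\}$ and five octahedra $\{x_i=0\}$. The inequalities $\langle\,\cdot\,,v_I\rangle\geq0$ define a projective polytope $P$ dual to $R$. The vertex of $P$ dual to a tetrahedron is orthogonal to four orthonormal vectors, so it is timelike. The vertex dual to $\{x_i=0\}$ is $u_i-\sum_j u_j$, which is null. All ten vertices pair positively with the timelike vector $\sum_I v_I$, so they lie in the same half of the light cone. Hence $P$ is a hyperbolic polytope of finite volume with five ideal vertices. Its facets are indexed by the sets $I$, and adjacent facets are orthogonal. Removing small horoballs at the ideal vertices leaves a manifold with corners $P^0$. The simplicial complex dual to its faces is $\partial R$, with each octahedron subdivided as a cone from its center.

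Now let $\Pi=D\times D'$, with facets $e_i=d_i\times D'$ and $f_i=D\times d'_{3i}$. Its dual complex is the join of two 5-cycles, in which $e_i$ is adjacent to $e_{i\pm1}$ and $f_i$ is adjacent to $f_{i\pm2}$. Remove the $\epsilon$-neighborhoods of the five squares $e_i\cap f_i$ to obtain $\Pi^0$. The four tetrahedra of the join around the edge $\{e_i,f_i\}$ form an octahedron with antipodal pairs
\[
(e_i,f_i),\qquad (e_{i-1},e_{i+1}),\qquad (f_{i-2},f_{i+2}),
\]
and in the dual complex of $\Pi^0$ this octahedron is subdivided as a cone from its center. This accounts for twenty of the twenty-five tetrahedra. The other five are $\{e_i,e_{i+1},f_{i+2},f_{i+4}\}$. Match the facets of $\Pi$ with those of $P$ by
\[
e_i\leftrightarrow\{i+2,i+3\},\qquad f_i\leftrightarrow\{i+1,i+4\}.
\]
The $i$th octahedron then consists of the sets not containing $i$, with antipodal vertices corresponding to disjoint sets. The $i$th remaining tetrahedron consists of the sets containing $i+3$. So $\Pi^0$ and $P^0$ are combinatorially equivalent.

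The product $\Sigma\times\Sigma'$ is glued from $\Pi\times G$, where $G=A\times A'$ and the facets of $\Pi$ are colored as the corresponding sides are. Transfer these colors to $P$ and glue $P\times G$ by the same rule. Facets of $P$ that meet in hyperbolic space correspond to facets of $\Pi$ that meet, so their colors are linearly independent. The result is therefore a complete hyperbolic manifold $H$ of finite volume. The manifolds $E$ and $H^0$ are glued from $\Pi^0\times G$ and $P^0\times G$.

It remains to compare smooth structures. In the Klein model $P$ and $\Pi$ are convex Euclidean polytopes, and we could have cut off the ideal vertices and the squares by affine hyperplanes instead. This gives manifolds with corners diffeomorphic to $P^0$ and $\Pi^0$. For $P$, slide along the rays out of each ideal vertex. For $\Pi$, slide along the vector field $r\partial_r+r'\partial_{r'}$, where $r$ and $r'$ are the normal Fermi coordinates of $d_i$ and $d'_{3i}$. In each case the flow is tangent to the nearby facets and transverse to both cuts. Combinatorially equivalent convex polytopes have isomorphic barycentric subdivisions. Transporting these to $\Pi^0$ and $P^0$ and applying $G$, we get isomorphic smooth triangulations of $E$ and $H^0$. Finally, PL homeomorphic smooth 4-manifolds are diffeomorphic \cite{Ce,HM}.
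\end{proof}

Each $T_i$ is a product of curves, so it has a product framing. This splits the first homology of the $i$th boundary component of $E$ as $\Z\mu_i\oplus H_1(T_i)$, where $\mu_i$ is the meridian. A \emph{slope} is a primitive class
\[
\sigma_i=m_i\mu_i+\lambda_i,\qquad \lambda_i\in H_1(T_i),
\]
and we choose its sign so that $m_i\geq0$. Given $\sigma=(\sigma_0,\dots,\sigma_8)$, let $E(\sigma)$ be the closed manifold formed by attaching nine copies of $T^2\times D^2$, with the circles $\partial D^2$ glued to the $\sigma_i$. Its diffeomorphism type depends only on $\sigma$. Torus surgery preserves the Euler characteristic and the signature, so these are $4$ and $0$, and $b^+=b^-=1+b_1$.

If $x$ and $y$ are interior points of pentagons, at distance more than $\epsilon$ from the sides, then the genus two surfaces
\[
F=\Sigma\times\{y\},\qquad F'=\{x\}\times\Sigma'
\]
lie in $E$, and hence in every filling. They have square zero and $F\cdot F'=1$.

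Let $\omega$ be the sum of the area forms of $\Sigma$ and $\Sigma'$. The tori $T_i$ and their product push-offs are Lagrangian, so the product framing is the Lagrangian framing. When every $m_i$ equals $1$, the filling $E(\sigma)$ is therefore obtained from $\Sigma\times\Sigma'$ by Luttinger surgery, and $\omega|_E$ extends to a symplectic form on it \cite{Lu,ADK}. All of this applies equally to the difference of the two area forms, which induces the opposite orientation.

\section{Smooth invariants of Dehn fillings}\label{s:sw}

For a \spinc structure $\s$ on a closed 4-manifold $X$, let $SW_X(\s)\in\Z$ be the Seiberg-Witten invariant. When $b^+(X)=1$ this depends on a component of the positive cone in $H^2(X;\R)$, and we follow the conventions of \cite[Section 1]{OS}. For a filling of $E$ we always take the component containing $F+F'$, identifying homology classes with their Poincar\'e duals.

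A filling with $b^+=1$ has $H^2(X;\R)$ spanned by $F$ and $F'$. A \spinc structure whose moduli space has non-negative dimension then satisfies $c_1(\s)^2\geq 8$, so $c_1(\s)$ is not orthogonal to the self-dual harmonic line of any metric. The invariant defined using a small perturbation is thus independent of the metric, and is a diffeomorphism invariant up to sign. It agrees with $SW_X(\s)$ when $c_1(\s)\cdot(F+F')<0$, and it changes only by a sign when $\s$ is conjugated.

We use the following two theorems.

\begin{theorem}[Taubes \cite{T1,T2}; see \cite{LL} for $b^+=1$]\label{t:taubes}
Let $(X,\omega)$ be a closed symplectic 4-manifold with canonical \spinc structure $\s_\omega$. If $b^+(X)=1$, use the component containing $[\omega]$. Then $SW_X(\s_\omega)=\pm1$. If $SW_X(\s_\omega+e)\neq0$ for some $e\in H^2(X;\Z)$, then $e\cdot[\omega]\geq0$, with equality only when $e=0$.
\end{theorem}

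\begin{theorem}[Morgan-Mrowka-Szab\'o \cite{MMS}]\label{t:mms}
Let $V$ be a compact oriented 4-manifold with $\partial V=T^3$ and $b^+(V)\geq1$. If $b^+(V)=1$, fix a component of its positive cone, and use it for the fillings of $V$ with $b^+=1$. For each \spinc structure $\tk$ on $V$ with $c_1(\tk)|_{\partial V}=0$, there is a homomorphism $\ell_\tk\colon H_1(\partial V)\to\Z$ such that
\[
\sum_{\s|_V=\tk}SW_{V(\tau)}(\s)=\pm\ell_\tk(\tau)
\]
for every slope $\tau$. The sign comes from the choice of homology orientation and does not depend on $\tk$.
\end{theorem}

Let $\tk_0$ be the restriction to $E$ of the canonical \spinc structure of $(\Sigma\times\Sigma',\omega)$. Its Chern class vanishes on $\partial E$ because the tori are Lagrangian, so it extends over every filling. It takes the value $-2$ on both $F$ and $F'$.

\begin{definition}
For a filling $E(\sigma)$, set
\[
S(\sigma)=\Big|\sum_{\s|_E=\tk_0}SW_{E(\sigma)}(\s)\Big|.
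\]
\end{definition}

The sum has finitely many non-zero terms. If $b^+>1$, this is because there are finitely many basic classes. If $b^+=1$, the values on $F$ and $F'$ determine $c_1(\s)$ up to torsion.

\begin{theorem}\label{t:formula}
For every filling, $S(\sigma)=m_0m_1\cdots m_8$. The same holds for the opposite orientation, with $\tk_0$ defined by the difference of the area forms.
\end{theorem}

\begin{proof}
We induct on the number of indices $i$ with $m_i\neq1$.

If there are none, then $E(\sigma)$ has a symplectic form extending $\omega|_E$. This form is positive on $F+F'$, so Theorem \ref{t:taubes} applies with our choice of component. The canonical \spinc structure extends $\tk_0$. Any other extension differs from it by a non-zero class $e$, dual to an integer combination of the core tori of the filling. Each core torus is homologous to a torus in $\partial E$, and $\omega$ is exact on $\partial E$, since it is exact on a tubular neighborhood of a Lagrangian. Hence $e$ has area zero. Only the canonical structure contributes to the sum, and $S(\sigma)=1$.

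Now suppose that $m_i\neq1$, and let $V$ be the result of filling the other eight boundary components of $E$ as prescribed by $\sigma$. It contains $F$ and $F'$, so $b^+(V)\geq1$. Apply Theorem \ref{t:mms} to every \spinc structure $\tk$ on $V$ that extends $\tk_0$. Evaluating on a basis of $H_1(\partial V)$ shows that only finitely many of the $\ell_\tk$ are non-zero. Their sum is a homomorphism $\ell$ such that the filling $V(\tau)$ has $S=|\ell(\tau)|$ for every slope $\tau$.

By the inductive hypothesis,
\[
|\ell(\mu_i+\lambda)|=\prod_{j\neq i}m_j\qquad\text{for every }\lambda\in H_1(T_i).
\]
So $\ell$ is bounded on the subgroup $H_1(T_i)$, and must vanish there. Therefore $S(\sigma)=|\ell(m_i\mu_i+\lambda_i)|=m_i|\ell(\mu_i)|=\prod_j m_j$.

The argument for the opposite orientation is identical, after reversing the orientation of $\Sigma'$.
\end{proof}

\begin{remark}
The point of the formula is that it does not involve the $\lambda_i$. We are free to spend them on making the slopes long and on killing first homology, and this has no effect on $S$.
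\end{remark}

\section{Families of long slopes, and the proof of Theorem \ref{t:main}}

By Proposition \ref{p:hyp} we may identify $\partial E$ with a union of flat horospherical 3-tori, and so each slope has a length. Only finitely many slopes have length at most $\max(L,2\pi)$, where $L$ is the constant of Theorem \ref{t:fill}. Write these slopes in the bases given by the meridians and the circle factors of the $T_i$, and fix an integer $N$ larger than the absolute values of all their coordinates. Any slope with a coordinate equal to $\pm N$ is then longer than both $L$ and $2\pi$.

For integers $k,m\geq0$, at least one of which is $1$, let $Z_{k,m}$ be the filling with slopes $\sigma_0=\mu_0+Ns$ and
\[
\begin{aligned}
\sigma_1&=m\mu_1+k\alpha_1+N\gamma', &\qquad \sigma_2&=\mu_2+\alpha_2-N\gamma',\\
\sigma_3&=\mu_3+\beta_1+N\delta', & \sigma_4&=\mu_4+\beta_2-N\delta',\\
\sigma_5&=\mu_5+\alpha_1'+N\delta, & \sigma_6&=\mu_6+\alpha_2'-N\delta,\\
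\sigma_7&=\mu_7+\beta_1'+N\gamma, & \sigma_8&=\mu_8+\beta_2'-N\gamma.
\end{aligned}
\]
All nine classes are primitive, and all nine are long. We set $X_m=Z_{1,m}$ and $Y_k=Z_{k,1}$.

\begin{lemma}\label{l:homology}
$H_1(Z_{k,m};\Z)=\Z/k\Z$.
\end{lemma}

\begin{proof}
There is an exact sequence
\[
H_2(\Sigma\times\Sigma')\to\Z^9\to H_1(E)\to H_1(\Sigma\times\Sigma')\to0.
\]
The first map records intersection numbers with the $T_i$, and the second sends the standard basis to the meridians. By \eqref{e:curves}, $T_0$ is null-homologous, while $T_1,\dots,T_8$ form part of a basis of $H_2(\Sigma\times\Sigma')$. Poincar\'e duality now shows that $\mu_1,\dots,\mu_8$ vanish in $H_1(E)$, and that $H_1(E)/\langle\mu_0\rangle=H_1(\Sigma\times\Sigma')$.

Choose $y\in\Sigma'$ at distance exactly $\epsilon$ from $s'$ and farther than $\epsilon$ from the other curves. The push-off $s\times\{y\}$ bounds a one-holed torus in $\Sigma\times\{y\}\subset E$. So $\sigma_0=\mu_0$ in $H_1(E)$, and $H_1(Z_{k,m})$ is the quotient of $H_1(\Sigma\times\Sigma')$ by $\lambda_1,\dots,\lambda_8$.

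By \eqref{e:curves}, adding the relations in the last three rows in pairs gives $\gamma=\delta'=\gamma'=0$. The eight relations then become
\[
k\alpha_1=0,\qquad \alpha_2=\beta_1=\beta_2=\beta_1'=\beta_2'=0,\qquad \alpha_1'=-N\alpha_1,\qquad \alpha_2'=N\alpha_1.
\]
Conversely, these imply the original eight. The group is cyclic, generated by $\alpha_1$, with the single relation $k\alpha_1=0$.
\end{proof}

To rule out complex structures we use a second metric on the fillings. It comes from the Gromov-Thurston $2\pi$ construction (see \cite{Sc} for higher dimensions). We include the construction because we need more than a bound on sectional curvature.

\begin{lemma}\label{l:metric}
If every slope in $\sigma$ is longer than $2\pi$, then $E(\sigma)$ has a metric with non-positive curvature operator that is hyperbolic on $E$. In particular, $E(\sigma)$ is aspherical.
\end{lemma}

\begin{proof}
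Write a boundary component of $E$ as $\R^3/\Lambda$, with the slope given by the vector $(l,0,0)\in\Lambda$. Use coordinates $(l\theta/2\pi,x,y)$ on $\R^3$, and choose $r_0$ with $1<r_0<l/2\pi$. The cusp is the region $r\leq r_0$ in the metric
\[
dr^2+f(r)^2d\theta^2+h(r)^2(dx^2+dy^2),
\]
where $f=(l/2\pi)e^{r-r_0}$ and $h=e^{r-r_0}$. By the choice of $r_0$, we can replace $f$ and $h$ by smooth, convex, non-decreasing functions on $[0,r_0]$ which are unchanged near $r_0$, and such that near $0$ we have $f=r$ and $h$ is a positive constant. This gives a smooth metric on $D^2\times\R^2$. The group $\Lambda/\langle(l,0,0)\rangle$ acts freely by isometries, and the quotient is the copy of $T^2\times D^2$ used in the filling. The curvature operator is diagonal on the coordinate 2-planes, with eigenvalues
\[
-\frac{f''}{f},\qquad -\frac{h''}{h},\qquad -\frac{f'h'}{fh},\qquad -\Big(\frac{h'}{h}\Big)^2,
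\]
none of which is positive. Asphericity follows from the Cartan-Hadamard theorem.
\end{proof}

\begin{proposition}[Sampson \cite{Sa}; see also \cite{CT}]\label{p:sampson}
Let $\phi$ be a harmonic map from a compact K\"ahler manifold $M$ to a Riemannian manifold whose curvature operator $\mathcal{R}$ is non-positive. Then $\langle\mathcal{R}(v\wedge w),\overline{v\wedge w}\rangle=0$ for all $p\in M$ and all $v,w\in d\phi(T_p^{1,0}M)$.
\end{proposition}

The next lemma adapts an argument that Carlson and Toledo \cite{CT} applied to closed hyperbolic manifolds.

\begin{lemma}\label{l:kahler}
If every slope in $\sigma$ is longer than $2\pi$, then every map from a compact K\"ahler surface to $E(\sigma)$ has degree zero.
\end{lemma}

\begin{proof}
Give $E(\sigma)$ the metric of Lemma \ref{l:metric}. By the Eells-Sampson theorem \cite{ES}, the map is homotopic to a harmonic map $\phi$. If $\phi(p)$ lies in the interior of $E$, then $\mathcal{R}=-\mathrm{id}$ at $\phi(p)$. Proposition \ref{p:sampson} then says that $d\phi(T^{1,0}_pM)$ has complex dimension at most one, so $d\phi_p$ has real rank at most two. By Sard's theorem some point in the interior of $E$ is a regular value, and that point can have no preimage.
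\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The slopes defining $Z_{k,m}$ are longer than $L$ and $2\pi$. So $Z_{k,m}$ has an Einstein metric by Proposition \ref{p:hyp} and Theorem \ref{t:fill}, and it is aspherical by Lemma \ref{l:metric}.

(1) Every meridional coefficient of $Y_k$ is $1$, so $Y_k$ is symplectic with either orientation, as explained at the end of Section \ref{s:link}. Its first homology is given by Lemma \ref{l:homology}.

(2) We have $H_1(X_m)=0$ and $\chi(X_m)=4$, so $H_2(X_m)$ is free of rank two. The classes $F$ and $F'$ span a unimodular sublattice, so they form a basis, and $X_m$ has the cohomology ring of $S^2\times S^2$. The manifolds $X_m$ differ only in the slope $\sigma_1$, so they are all log transforms on the core torus of that filling in $X_1$. This torus is disjoint from $F$ and $F'$, and hence is null-homologous.

A \spinc structure on $X_m$ is determined by its Chern class $2pF+2qF'$, and its moduli space has dimension $2pq-2$. The small perturbation invariant can be non-zero only if $pq\geq1$, and by conjugation we may assume that $p,q<0$. Then the invariant is $SW_{X_m}$. The adjunction inequality for $b^+=1$ and $b_1=0$ \cite[Theorem 1.1]{OS} says that if $SW_{X_m}(\s)\neq0$, and $C$ is an embedded surface of positive genus $g$ representing a non-zero class of square zero in the closure of the chosen component, then $-c_1(\s)\cdot C\leq2g-2$. Applying this to $F$ and $F'$ forces $p=q=-1$. The class $-2F-2F'$ belongs to the unique extension of $\tk_0$ to $X_m$, so its invariant is $\pm m$ by Theorem \ref{t:formula}. The same argument applies to the opposite orientation.

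The manifold $X_1=Y_1$ is symplectic. Conversely, suppose that $X_m$ has a symplectic form $\eta$, and orient $X_m$ by $\eta$. The canonical class $K$ is characteristic of square $8$, and $K\cdot[\eta]\neq0$ because $b^+=1$. If $K\cdot[\eta]<0$, then $X_m$ is a rational or ruled surface \cite{Liu,OO}, and these are not aspherical. So $K\cdot[\eta]>0$. Since $c_1(\s_\eta)=-K$, the invariant of $\s_\eta$ in Theorem \ref{t:taubes} is then the small perturbation invariant. Hence $m=1$.

(3) The first statement is Lemma \ref{l:kahler}. Suppose that a compact complex surface is homotopy equivalent to an $n$-fold cover of $Z_{k,m}$. It has Euler characteristic $4n$ and signature $0$, so $c_1^2=8n>0$, and it is therefore projective \cite[Theorem IV.6.2]{BHPV}. But it maps to $Z_{k,m}$ with degree $\pm n$, contrary to the first statement.
\end{proof}

\end{document}
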